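\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}

\title[The Calabi-Yau equation and curves of nonnegative square]{The Calabi-Yau equation, K\"ahler currents and curves of nonnegative square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the values of $b^+$ for which the Demailly-P\u{a}un theorem on nef classes extends to all almost K\"ahler four-manifolds: it does for $b^+=1$, and for no larger value. We then show that solutions of Donaldson's Calabi-Yau equation, with smooth nondegenerate data, can contract pseudoholomorphic curves of any nonnegative self-intersection.
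\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a closed connected almost complex four-manifold. An \emph{almost K\"ahler form} is a closed positive definite $(1,1)$ form. Given a smooth volume form $\sigma$, Donaldson \cite{Do} proposed looking for almost K\"ahler solutions of the \emph{Calabi-Yau equation}
\begin{equation} \label{cy}
\omega^2=\sigma.
\end{equation}
He conjectured that Yau's estimates \cite{Ya} continue to hold if $\omega$ is cohomologous to a fixed symplectic form taming $J$. Partial results can be found in \cite{We, TWY, TW, FLSV}. A proof of one of the intended applications, that tamed structures are almost K\"ahler, was recently announced in \cite{OA}.

Here we ask what happens when the class of $\omega$ approaches the boundary of the almost K\"ahler cone. Call a class $\alpha\in H^2(M;\RR)$ \emph{nef} if it is a limit of classes of almost K\"ahler forms. A \emph{K\"ahler current} is a closed $(1,1)$ current which dominates a positive definite form.

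For integrable $J$, the answer for a nef class with $\alpha^2>0$ is well known and has two parts. First, $\alpha$ contains a K\"ahler current, by the theorem of Demailly-P\u{a}un \cite{DP} (for surfaces see also \cite{Bu, La}). Second, as the class tends to $\alpha$, solutions of (\ref{cy}) can degenerate only along the curves on which $\alpha$ vanishes \cite{BEGZ, CT}. These curves have negative self-intersection by the Hodge index theorem, in accordance with Grauert's contraction criterion \cite{Gr}.

We are not aware of earlier work deciding whether these statements hold without integrability. We begin with the first of them.

\begin{theorem} \label{thm1}
The following hold.
\begin{enumerate}
\item[(i)] If $b^+(M)=1$, then every nef class $\alpha$ with $\alpha^2>0$ contains a K\"ahler current.
\item[(ii)] For each $b\ge2$ there is an almost K\"ahler four-manifold with $b^+=b$, and a nef class $\alpha$ on it with $\alpha^2>0$, which contains a smooth semipositive $(1,1)$ form but no K\"ahler current.
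\end{enumerate}
\end{theorem}

Two comments are in order.

\medskip
\noindent
1) Part (i) is a quick consequence of Sullivan's duality \cite{Su} (cf. \cite{LZ}) and may well be known to experts. Part (ii) uses Thurston's construction of symplectic forms on surface bundles \cite{Th}. For $b=2$ the example is the Kodaira-Thurston manifold.

\medskip
\noindent
2) If $\omega$ is an almost K\"ahler form in (ii), then $\alpha-\ve[\omega]$ contains no closed positive current, although $\alpha^2-2\ve\,\alpha\cdot[\omega]>0$ for small $\ve>0$. So the transcendental Morse inequality of \cite{BDPP}, proved for K\"ahler manifolds by Tosatti \cite{To}, fails for almost K\"ahler four-manifolds.

\medskip

The semipositive form in our proof of (ii) is degenerate on an open set. One might hope to recover the K\"ahler picture by assuming that $\alpha$ is reached by solutions of (\ref{cy}) whose volume forms stay smooth and positive. Indeed on a K\"ahler manifold, a class contains a K\"ahler current as soon as it contains a positive current with nonzero absolutely continuous volume \cite{Bo}. Our main result shows that both the existence of a K\"ahler current and the negativity of the contracted curves can fail even then.

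\begin{theorem} \label{thm2}
For each integer $d\ge0$ there exist a closed almost complex four-manifold $(M,J)$, a smooth volume form $\sigma$, an embedded $J$-holomorphic curve $C$, and almost K\"ahler forms $\omega_t$, $0<t\le t_0$, with the properties below. If $d\ge1$ then $C$ is connected, of genus $d+1$ and self-intersection $d$. If $d=0$ then $C$ consists of two disjoint tori of self-intersection zero. As $t\to0$,
\begin{enumerate}
\item[(i)] $\omega_t^2\to\sigma$ in $C^\infty(M)$, and $\omega_t^2=\sigma$ on a fixed neighborhood of $C$.
\item[(ii)] $\omega_t$ converges, smoothly on $M\setminus C$ and as currents on $M$, to a closed positive current $\omega_0$ with $\omega_0^2=\sigma$ on $M\setminus C$. Its class $\alpha$ is nef, with $\alpha^2>0$ and $\alpha\cdot C=0$.
\item[(iii)] $(M,\omega_t)$ has a Gromov-Hausdorff limit, homeomorphic to $M$ with each component of $C$ contracted to a point.
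\item[(iv)] The rescalings $(M,t^{-1}\omega_t,J)$, based at a point of $C$, converge smoothly to a complete almost K\"ahler manifold with volume growth of order $r^4$ and nowhere vanishing Nijenhuis tensor. If $d=0$, its Chern-Ricci form vanishes.
\item[(v)] The class $\alpha$ contains no K\"ahler current.
\end{enumerate}
\end{theorem}

We add a few remarks on the scope of this theorem.

\medskip
\noindent
1) It does not decide Donaldson's conjecture. The limiting class vanishes on $C$, and so contains no taming form.

\medskip
\noindent
2) The structure $J$ is independent of $t$. One can instead keep the volume form exactly equal to $\sigma$ and let the almost complex structures converge smoothly. To do so, multiply $\omega_t$ by a constant tending to $1$ and apply Moser's theorem on volume forms.

\medskip
\noindent
3) For $d=0$, the manifold is the product of a torus and a surface of genus two, and it contains no irreducible $J$-holomorphic curve of negative self-intersection at all.

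\medskip
\noindent
4) By (iv), a blow-up limit of solutions of (\ref{cy}) with smoothly convergent data need not be K\"ahler.

\medskip
\noindent
5) Near $C$ we use a non-integrable variant of the Calabi ansatz \cite{Ca}, on a square root of the canonical bundle of $C$. The Nijenhuis tensor contributes a positive term to the volume form. This term takes over the role played in the K\"ahler case by the negativity of the normal bundle.

\medskip

Section \ref{sec:pre} fixes conventions and records an algebraic lemma. Theorem \ref{thm1} is proved in Section \ref{sec:one}, and Theorem \ref{thm2} in Section \ref{sec:two}.

\section{Preliminaries} \label{sec:pre}

We orient $M$ by $J$, and identify a positive definite $(1,1)$ form $\omega$ with the metric $\omega(\cdot,J\cdot)$. A closed real $2$-form \emph{tames} $J$ if its $(1,1)$ part is positive definite. Such a form has positive square. A real current $T$ of type $(1,1)$ is \emph{positive} if $\int_M T\wedge\tau\ge0$ for every smooth $2$-form $\tau$ whose $(1,1)$ part is semipositive.

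Suppose $(M,J)$ admits an almost K\"ahler form $\omega$, and let $\mathcal E\subset H^2(M;\RR)$ be the convex cone of classes of closed positive currents. The mass of such a current $T$ is $[T]\cdot[\omega]$, so $\mathcal E$ is closed. We use the following case of \cite[Theorems I.7 and III.2]{Su}.

\begin{theorem}[Sullivan] \label{sul}
If a class $\beta\in H^2(M;\RR)$ is strictly positive on $\mathcal E\setminus\{0\}$, then it contains a form taming $J$.
\end{theorem}

The next lemma contains all the pointwise algebra we need.

\begin{lemma} \label{alg}
Let $\zeta,\xi$ be complex $1$-forms which, together with their conjugates, form a coframe. Let $A,B$ be real functions and $b,e$ complex functions. Define $J$ by declaring $\zeta$ and $\vt=\xi-b\ov\zeta$ to be of type $(1,0)$, and put $\nu=\ii\zeta\wedge\ov\zeta$ and $\mu=\ii\xi\wedge\ov\xi$. Then
\[
\omega=B\nu+A\mu+2\im\big((A\ov b\,\xi+e\,\ov\xi)\wedge\zeta\big)
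\]
is of type $(1,1)$, and
\[
\omega^2=2\big(AB+A^2|b|^2-|e|^2\big)\,\nu\wedge\mu .
\]
It is positive definite wherever $A>0$ and $\omega^2>0$.
\end{lemma}

\begin{proof}
Substituting $\xi=\vt+b\ov\zeta$ gives
\begin{equation} \label{mu}
\mu=\ii\vt\wedge\ov\vt-|b|^2\nu-2\im(\ov b\,\vt\wedge\zeta),
\end{equation}
as well as $\im(\ov b\,\xi\wedge\zeta)=\im(\ov b\,\vt\wedge\zeta)+|b|^2\nu$ and $\ov\xi\wedge\zeta=\ov\vt\wedge\zeta$. Therefore
\begin{equation} \label{oneone}
\omega=(B+A|b|^2)\nu+A\ii\vt\wedge\ov\vt+2\im(e\,\ov\vt\wedge\zeta).
\end{equation}
This is a $(1,1)$ form. Its Hermitian matrix has diagonal entries $B+A|b|^2$ and $A$, and off-diagonal entries $e$ and $\ov e$. Since $\nu\wedge\mu=\nu\wedge\ii\vt\wedge\ov\vt$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm1}} \label{sec:one}

For (i), fix an almost K\"ahler form $\omega$ and let
\[
\mathcal P=\{\beta\in H^2(M;\RR)\mid \beta^2>0,\ \beta\cdot[\omega]>0\}.
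\]
Every taming class lies in $\mathcal P$. If $\beta$ belongs to the dual cone $\mathcal E^*$, then $\beta+\ve[\omega]$ is a taming class for all $\ve>0$, by Theorem \ref{sul}. Hence $\mathcal E^*\subset\ov{\mathcal P}$. When $b^+=1$ the cone $\ov{\mathcal P}$ is its own dual, so
\[
\ov{\mathcal P}\subset\mathcal E^{**}=\mathcal E.
\]
A nef class $\alpha$ with $\alpha^2>0$ lies in the open set $\mathcal P$. Thus $\alpha-\ve[\omega]\in\mathcal E$ for small $\ve>0$, which proves (i).

For (ii), let $F$ be a closed oriented surface of genus $b-1$. Choose disjoint annuli $A_1,\dots,A_{b-1}$ in $F$ whose core curves are independent in homology. Take coordinates $(r,s)\in[-1,1]\times S^1$ on each of them, and an area form $\beta$ on $F$ equal to $dr\wedge ds$ there. Let $\phi$ be the product of Dehn twists of the form $(r,s)\mapsto(r,s+k(r))$, one in each annulus. Then $\phi$ preserves $\beta$. It also preserves the closed $1$-form $a=\chi_1(r)dr$ supported in $A_1$, where $\chi_1\ge0$ is a bump function.

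Next take a thin annulus $A'$ which crosses $A_1$ once, with a transverse coordinate equal to $s$ on $A'\cap A_1$. A bump function of this coordinate gives a closed $1$-form $a'$, supported in $A'$, such that $a\wedge a'$ is nonnegative and not identically zero. We may assume there is a disc $D\subset F$ disjoint from all the annuli.

Let $Y$ be the mapping torus of $\phi$, with base coordinate $y\in[0,1]$, and let $M=S^1\times Y$, with coordinate $x$ on $S^1$. The $\phi$-invariant part of $H^1(F;\RR)$ has dimension $b-1$, so $b_1(Y)=b$. Since $M$ has signature zero and $b_2(M)=2b_1(Y)$, we get $b^+(M)=b$.

For a bump function $\chi_2\ge0$ supported in $(0,1)$, define
\[
\theta=\beta+dx\wedge a+\chi_2(y)\,a'\wedge dy,\qquad \nu=dx\wedge dy.
\]
These are well defined closed forms on $M$. With the orientation $\beta\wedge\nu$,
\[
\theta^2=2\chi_2(y)\,a\wedge a'\wedge\nu\ge0,\qquad\int_M\theta^2>0.
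\]

The form $\theta$ is positive on the vertical bundle $V$ of $M\to T^2$. Let $H$ be the $\theta$-orthogonal complement of $V$. Choose $J$ preserving $V$ and $H$, and compatible with $\beta|_V$ and $\nu|_H$. Since $\theta^2\ge0$, the form $\theta|_H$ is a nonnegative multiple of $\nu|_H$. So $\theta$ is a semipositive $(1,1)$ form, and $\theta+t\nu$ is almost K\"ahler for every $t>0$. In particular $\alpha=[\theta]$ is nef.

On $T^2\times D$ we have $\theta=\beta$. If $\chi_3\ge0$ is a bump function on $D$, then $\tau=\chi_3\beta$ is a closed semipositive $(1,1)$ form on $M$ with $\theta\wedge\tau=0$. A K\"ahler current $T\in\alpha$ would give
\[
0<\int_M T\wedge\tau=\int_M\theta\wedge\tau=0,
\]
which is absurd. This completes the proof of Theorem \ref{thm1}.

\section{Contracting curves} \label{sec:two}

To prove Theorem \ref{thm2} we first solve (\ref{cy}) on the total space of a line bundle, and then transplant the solutions to a closed manifold.

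Let $\Sigma$ be a compact Riemann surface of genus $d+1$. Let $L$ be a holomorphic line bundle with $L^2=K_\Sigma$, so that $\deg L=d$, and let $X$ be its total space. A constant curvature metric on $\Sigma$ induces a Hermitian metric on $L$. For a local unit section $\mathbf e$ of $L$, let $w$ be the corresponding fiber coordinate, put $\zeta=\mathbf e^2$, and write the Chern connection as $\nabla\mathbf e=-\ii\gamma\otimes\mathbf e$. With $\nu=\ii\zeta\wedge\ov\zeta$ we have
\[
d\zeta=-2\ii\gamma\wedge\zeta,\qquad d\gamma=\kappa\nu,\qquad\kappa\int_\Sigma\nu=2\pi d,
\]
for a constant $\kappa$. After scaling the metric we may assume that
\begin{equation} \label{kappa}
0\le\kappa<\frac49.
\end{equation}
If $d=0$ we take $L$ trivial, $\zeta=dz$ and $\gamma=0$.

Put $\xi=dw-\ii\gamma w$. Define $J$ on $X$ by declaring
\[
\zeta\qquad\text{and}\qquad\vt=\xi-\ov w\,\ov\zeta
\]
to be of type $(1,0)$. If $\mathbf e$ is multiplied by a function $u$ of modulus one, then both $\xi$ and $\ov w\,\ov\zeta$ are multiplied by $u^{-1}$. So $J$ is globally defined and smooth. It is invariant under the dilations $\delta_r(w)=rw$, $r>0$. The zero section $\Sigma$ is $J$-holomorphic, with self-intersection $d$. The structure equations give
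\begin{equation} \label{dtheta}
d\vt=\ii\gamma\wedge\vt-\ii\kappa w\nu-(\ov\vt+w\zeta)\wedge\ov\zeta.
\end{equation}
The $(0,2)$ part of $d\vt$ is $-\ov\vt\wedge\ov\zeta$, so the Nijenhuis tensor vanishes nowhere.

We will use the globally defined quantities $w^2\zeta$ and
\[
\rho=|w|^2,\quad\mu=\ii\xi\wedge\ov\xi,\quad\eta=\frac{\ii}{2}(w\ov\xi-\ov w\xi),\quad\sigma=2\nu\wedge\mu.
\]
They satisfy $d\rho=\ov w\xi+w\ov\xi$ and
\begin{equation} \label{ids}
d\eta=\mu-\kappa\rho\nu,\qquad d\rho\wedge\eta=\rho\mu,\qquad d(w^2\zeta)=2w\,\xi\wedge\zeta.
\end{equation}
Given $t\ge0$ and a real function $q=q(\rho)$, write
\[
p=\rho q',\qquad m=p+q,
\]
and define the closed form
\[
\Omega[t,q]=t\nu+d\Big(\frac m\rho\,\eta+2q'\im(w^2\zeta)\Big).
\]
It is smooth across $\Sigma$ if $q$ is smooth on $[0,\infty)$ and $q(0)=0$.

\begin{proposition} \label{ansatz}
The form $\Omega[t,q]$ is of type $(1,1)$, and
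\[
\Omega[t,q]^2=\Big(tm-\frac\kappa2m^2+2p^2\Big)'\,\sigma.
\]
It is positive definite wherever $m'>0$ and its square is positive.
\end{proposition}

\begin{proof}
From (\ref{ids}) and $m'=2q'+\rho q''$ we obtain
\begin{equation} \label{expand}
\Omega[t,q]=(t-\kappa m)\nu+m'\mu+2\im\big((m'w\,\xi+q''w^3\,\ov\xi)\wedge\zeta\big).
\end{equation}
Apply Lemma \ref{alg} with $A=m'$, $B=t-\kappa m$, $b=\ov w$ and $e=q''w^3$, noting that
\[
A^2|b|^2-|e|^2=\rho(m'-\rho q'')(m'+\rho q'')=4pp'. \qedhere
\]
\end{proof}

Thus $\Omega[t,q]^2=\sigma$ as soon as
\begin{equation} \label{ode}
tm-\frac\kappa2m^2+2p^2=\rho.
\end{equation}
Differentiating and using $p'=m'-p/\rho$ leads to the system
\begin{equation} \label{sys}
q'=\frac p\rho,\qquad m'=\frac{1+4p^2/\rho}{t+4p-\kappa m}.
\end{equation}
Conversely, the two sides of (\ref{ode}) differ by a constant along any solution of (\ref{sys}).

For $t=0$, condition (\ref{kappa}) provides the explicit solution
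\[
q_0=2c\sqrt\rho,\qquad p_0=c\sqrt\rho,\qquad m_0=3c\sqrt\rho,\qquad c=\Big(2-\frac{9\kappa}2\Big)^{-1/2}.
\]
The form $\Omega_0=\Omega[0,q_0]$ is almost K\"ahler on $X\setminus\Sigma$, with $\Omega_0^2=\sigma$. The next lemma will give its smoothing.

\begin{lemma} \label{odelemma}
For $t=1$, equation (\ref{ode}) has a smooth solution $q$ on $[0,\infty)$ such that $q(0)=0$, $m'>0$, the function $\sqrt\rho\,m'$ is bounded, and
\[
\frac q{\sqrt\rho}\to2c,\qquad\frac p{\sqrt\rho}\to c\qquad\text{as }\rho\to\infty.
\]
\end{lemma}

\begin{proof}
Near $\rho=p=q=0$ we can solve (\ref{ode}) for $p$. This gives
\[
\rho q'=\Phi(\rho,q),
\]
where $\Phi$ is real analytic and equals $\rho-q$ up to higher order terms. The Briot-Bouquet theorem \cite[Section 11.1]{Hi} says that such an equation has a unique analytic solution with $q(0)=0$, provided that $\Phi(0,0)=0$ and $\Phi_q(0,0)$ is not a positive integer. Here $\Phi_q(0,0)=-1$. The solution has $q'(0)=1/2$ and $m'(0)=1$. In particular, for small $\rho>0$,
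\begin{equation} \label{region}
0<q<2p.
\end{equation}

We claim that the solution of (\ref{sys}) continues for all $\rho>0$ and satisfies (\ref{region}). As long as (\ref{region}) holds we have $0<m<3p$. So the denominator in (\ref{sys}) is at least $1+(4-3\kappa)p$, the functions $q$ and $m$ are increasing, and (\ref{ode}) gives $p\le c\sqrt\rho$. The claim can therefore fail only if there is a first $\rho>0$ at which $q=2p>0$. At such a point $m=3p$ and $\rho=3p+(2-9\kappa/2)p^2$. Hence
\[
\begin{split}
(2p-q)'=2m'-\frac{3p}\rho&=\frac{2\rho+8p^2-3p\,(1+(4-3\kappa)p)}{\rho\,(1+(4-3\kappa)p)}\\
&=\frac{3p}{\rho\,(1+(4-3\kappa)p)}>0.
\end{split}
\]
This is impossible at the first zero of a positive function, and the claim is proved. Note that $m'>0$ everywhere.

Now put $x=p/\sqrt\rho$ and $y=q/\sqrt\rho$, so that $0<y<2x\le2c$ and
\begin{equation} \label{xy}
\rho y'=x-\frac y2,\qquad\frac{x+y}{\sqrt\rho}-\frac\kappa2(x+y)^2+2x^2=1.
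\end{equation}
Then $y$ increases to a limit $y_\infty>0$. Every accumulation point of $x$ as $\rho\to\infty$ lies in $[y_\infty/2,\infty)$ and solves
\[
2x^2-\frac\kappa2(x+y_\infty)^2=1.
\]
The left side is strictly increasing on that interval, so $x$ has a limit $x_\infty$. As $y$ is bounded, the first equation in (\ref{xy}) forces $x_\infty=y_\infty/2$. The second then gives $x_\infty=c$. Finally,
\[
\sqrt\rho\,m'=\frac{1+4x^2}{\rho^{-1/2}+4x-\kappa(x+y)}
\]
has a finite limit at infinity, and so is bounded.
\end{proof}

For $t>0$ set
\[
q_t(\rho)=t\,q(\rho/t^2),\qquad\Omega_t=\Omega[t,q_t],
\]
and write $p_t,m_t$ for the corresponding functions. Then $q_t$ solves (\ref{ode}), so $\Omega_t$ is an almost K\"ahler form on all of $X$ with $\Omega_t^2=\sigma$. Since $\delta_r^*\Omega[t,q]=\Omega[t,q(r^2\,\cdot)]$, we have
\begin{equation} \label{scale}
\Omega_t=t\,\delta_{1/t}^*\Omega_1,\qquad\delta_r^*\Omega_0=r\,\Omega_0.
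\end{equation}
From now on $K$ denotes a constant independent of $t$ and $\ve$.

\begin{lemma} \label{model}
The forms $\Omega_t$ have the following properties.
\begin{enumerate}
\item[(a)] As $t\to0$, $\Omega_t\to\Omega_0$ in $C^\infty_{\rm loc}(X\setminus\Sigma)$ and in $L^1_{\rm loc}(X)$.
\item[(b)] $(X,\Omega_1)$ is complete, with volume growth of order $r^4$. If $d=0$, its Chern-Ricci form vanishes.
\item[(c)] The set $\{\rho\le\ve\}$ has $\Omega_t$-diameter at most $K(\sqrt t+\ve^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{odelemma}, $(q_t,m_t)\to(q_0,m_0)$ locally uniformly on $(0,\infty)$. The right side of (\ref{sys}) is smooth in $(t,\rho,q,m)$ near the limit, so all derivatives converge too. On $\{\rho\le1\}$ we have $m_t'\le K/|w|$, while $t-\kappa m_t+\rho m_t'$ is bounded for $t\le 1$. By (\ref{oneone}) and positivity, the coefficients of $\Omega_t$ are dominated by the integrable function $K/|w|$. This proves (a).

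By (a) and (\ref{scale}), $\Omega_1$ and $\Omega_0$ are uniformly equivalent on $\{\rho\ge1\}$. With respect to $\Omega_0$, the shell $\{R\le\rho\le4R\}$ is a copy of $\{1\le\rho\le4\}$ with lengths multiplied by $R^{1/4}$. So for $R\ge1$, both the $\Omega_1$-diameter of $\{\rho\le R\}$ and the distance from $\Sigma$ to its boundary are comparable to $R^{1/4}$. Its volume is proportional to $R$. This gives completeness and the volume growth, and (c) follows by scaling.

Finally, suppose $d=0$. Then $\zeta\wedge\vt$ is a global $(2,0)$ form. It has constant length because $\Omega_1^2=\sigma$, and by (\ref{dtheta}) its exterior derivative has type $(1,2)$. The torsion of the Chern connection has no $(1,1)$ part. Hence the connection form of the canonical bundle in this frame has no $(0,1)$ part. Being purely imaginary, it vanishes, and so does the Chern-Ricci form.
\end{proof}

We now cut off these solutions. Let $\chi(\rho)$ be a smooth function equal to $1$ for $\rho\le1$ and to $0$ for $\rho\ge2$. Define
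\[
\hat q_t=\begin{cases}\chi q_t+(1-\chi)(q_0+t/\kappa)&\text{if }d\ge1,\\ \chi q_t+(1-\chi)q_0&\text{if }d=0,\end{cases}
\qquad\hat\Omega_t=\Omega[t,\hat q_t].
\]
By Proposition \ref{ansatz}, $\hat\Omega_t$ is a closed $(1,1)$ form for the same $J$. It equals $\Omega_t$ on $\{\rho\le1\}$ and converges smoothly to $\Omega_0$ on $\{1\le\rho\le2\}$. On $\{\rho\ge2\}$, formula (\ref{expand}) shows that
\begin{equation} \label{outside}
\hat\Omega_t=\begin{cases}\Omega_0&\text{if }d\ge1,\\ \Omega_0+t\nu&\text{if }d=0.\end{cases}
\end{equation}
Hence $\hat\Omega_t$ is almost K\"ahler for all small $t>0$. It remains to close up the region $U=\{\rho\le3\}$.

\medskip
\noindent
\emph{The case $d\ge1$.} By (\ref{scale}), the generator of the dilations is a Liouville vector field for $\Omega_0$. It points out of $U$, so $\partial U$ is a convex contact type boundary. By Etnyre-Honda \cite[Theorem 1.3]{EH}, every closed contact three-manifold is the concave boundary of a compact symplectic four-manifold. Attach such a cap to $U$, after rescaling it and inserting a piece of the symplectization. We obtain a closed manifold $M\supset U$ and a symplectic form $\omega_0$ on $M\setminus\Sigma$ extending $\Omega_0$.

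Extend $J$ from $U$ to $M$ so that it is compatible with $\omega_0$ off $\Sigma$. Put $C=\Sigma$. By (\ref{outside}) we may define $\omega_t=\hat\Omega_t$ on $U$ and $\omega_t=\omega_0$ elsewhere.

\medskip
\noindent
\emph{The case $d=0$.} Let $E=\CC/\Lambda$ be a second torus, with flat coordinate $Z$. Let $F\to E$ be a double cover branched over two points $Z_1,Z_2$, with ramification points $P_1,P_2$. We take $E$ so large, and the two points so far apart, that the discs $|Z-Z_j|<2c$ are embedded and disjoint. Over each disc there is a coordinate $v$ with $Z-Z_j=v^2$. Put $w=v|v|/c$, so that $|w|<2$ and
\[
Z-Z_j=\frac{c\,w^2}{|w|}=q_0'w^2.
\]
Give $F$ the smooth structure in which $w$ is a chart at $P_j$, leaving the smooth structure elsewhere unchanged. Then $M=\Sigma\times F$ contains two copies of $U$, with zero sections $C=\Sigma\times\{P_1,P_2\}$.

Choose a complex structure on $F$, inducing the given orientation, for which $w$ is holomorphic on $\{\rho\le3\}$. Choose an area form $\beta$ on $F\setminus\{P_1,P_2\}$ equal to $m_0'\mu$ on $\{0<\rho\le3\}$. The closed form
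\[
\omega_0=\beta+2\im(dZ\wedge dz)
\]
on $M\setminus C$ agrees with $\Omega_0$ in both copies of $U$.

In a local holomorphic coordinate $u$ on $F\setminus\{P_1,P_2\}$ write $\beta=A\ii du\wedge d\ov u$. Define $J$ by declaring
\[
dz\qquad\text{and}\qquad du-b\,d\ov z,\qquad b=\ov{Z_u}/A,
\]
to be of type $(1,0)$. This does not depend on $u$, since $b$ transforms as a vector field. In each copy of $U$ we have $Z_w=m_0'w$ and hence $b=\ov w$. So $J$ agrees there with the model structure, and extends smoothly across $C$. Lemma \ref{alg}, with $B=0$ and $e=Z_{\ov u}$, shows that $\omega_0$ is of type $(1,1)$. It is positive definite, because $|Z_u|^2-|Z_{\ov u}|^2$ is the Jacobian of an orientation preserving local diffeomorphism. By (\ref{outside}) we may define $\omega_t=\hat\Omega_t$ on the copies of $U$ and $\omega_t=\omega_0+t\nu$ elsewhere.

This $J$ is invariant under the translations of $\Sigma$. An irreducible $J$-holomorphic curve is therefore either an orbit, which has square zero, or is homologous to a distinct translate of itself. In the second case its square is nonnegative, by positivity of intersections \cite{MW}. This justifies Remark 3 after Theorem \ref{thm2}.

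\begin{proof}[Proof of Theorem \ref{thm2}]
In both cases $\omega_0^2$ agrees near $C$ with the smooth model volume form. It therefore extends to a smooth volume form $\sigma$ on $M$. We have $\omega_t^2=\sigma$ on $\{\rho\le1\}$, and $\omega_t\to\omega_0$ smoothly away from $C$. This is (i).

By Lemma \ref{model}(a), $\omega_t\to\omega_0$ in $L^1(M)$. So $\omega_0$ is a closed positive current and $[\omega_t]\to\alpha=[\omega_0]$. We get $\alpha^2=\lim\int_M\omega_t^2=\int_M\sigma>0$. Each component of $C$ has $\omega_t$-area $t\int_\Sigma\nu$, so $\alpha$ vanishes on it. This proves (ii).

For (iii), let $M_\ve$ be the complement of $\{\rho<\ve\}$ in $M$. By (\ref{scale}), the metric completion $\hat M$ of $(M\setminus C,\omega_0)$ adds one point for each component of $C$, and is homeomorphic to the stated quotient of $M$. Fix $\ve$ and take $t\ge0$ sufficiently small. Each component of $\partial M_\ve$ has intrinsic $\omega_t$-diameter at most $K\ve^{1/4}$. A path with endpoints in $M_\ve$ can be rerouted along each boundary component, from its first to its last visit there. So the $\omega_t$-distance between points of $M_\ve$ differs by at most $K\ve^{1/4}$ from their intrinsic distance in $M_\ve$. The intrinsic distances converge uniformly as $t\to0$. Moreover $M_\ve$ is $K\ve^{1/4}$-dense both in $(M,\omega_t)$, by Lemma \ref{model}(c), and in $\hat M$. Letting $t\to0$ and then $\ve\to0$ gives (iii).

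By (\ref{scale}), the map $\delta_{1/t}$ identifies $(\{\rho\le1\},t^{-1}\omega_t,J)$ with $(\{\rho\le t^{-2}\},\Omega_1,J)$. So (iv) follows from Lemma \ref{model}(b) and (\ref{dtheta}).

For (v) we use Thom forms with a logarithmic cutoff, as in McDuff's inflation procedure \cite{Mc}. Fix a component $\Sigma$ of $C$. Given $\ve>0$, choose a smooth function $h(\rho)$ which vanishes near $0$, equals $1$ for $\rho\ge1$, and satisfies $0\le\rho h'\le\ve$. By (\ref{ids}), the form
\[
\tau=\kappa\nu+d\Big(\frac h\rho\,\eta\Big)=\kappa(1-h)\nu+h'\mu
\]
is closed and supported in $\{\rho\le1\}$. Its fiber integral is $2\pi$, so it is Poincar\'e dual to $2\pi[\Sigma]$. By (\ref{mu}), its $(1,1)$ part is
\[
\big(\kappa(1-h)-\rho h'\big)\nu+h'\ii\vt\wedge\ov\vt\ \ge\ -\ve\nu.
\]
Hence every closed positive current $T$ on $M$ satisfies
\[
2\pi\,[T]\cdot\Sigma=\int_M T\wedge\tau\ge-\ve\int_{\{\rho\le1\}}T\wedge\nu.
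\]
Letting $\ve\to0$ gives $[T]\cdot\Sigma\ge0$. If $\alpha$ contained a K\"ahler current, then $\alpha-s[\omega_{t_0}]$ would contain a closed positive current for some $s>0$. But this class has degree $-st_0\int_\Sigma\nu<0$ on $\Sigma$. This contradiction proves (v).
\end{proof}

\end{document}
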